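\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{pro}[thm]{Proposition}
\newcommand{\al}{\alpha}
\newcommand{\be}{\beta}
\newcommand{\ga}{\gamma}
\newcommand{\la}{\lambda}
\newcommand{\si}{\sigma}
\newcommand{\ta}{\theta}
\newcommand{\bp}{\mathbf{p}}
\newcommand{\bt}{\mathbf{t}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\bbC}{\mathbb{C}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\bbE}{\mathbb{E}}
\newcommand{\bbP}{\mathbb{P}}

\title[The scope of the KP hierarchy, and triangulations]{The exact scope of the KP hierarchy for branched covers, and triangulations of large genus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Goulden and Jackson proved that the generating series for branched covers of the sphere, with two ramification profiles recorded in full and the others by their numbers of parts, solves the KP hierarchy. We consider the same series for a target of genus $h$, with $k$ full profiles and Jack parameter $\al>0$, and prove a dichotomy. If $\al=1$, $h=0$ and $k\le2$, the KP equations generate all algebraic relations among its derivatives in one set of variables. In every other case, including that of non-oriented covers, it satisfies no algebraic partial differential equation at all. We then solve asymptotically the recurrence for triangulations that Goulden and Jackson derived from their theorem. The result is an explicit asymptotic equivalent for the number of rooted triangulations as the genus tends to infinity, uniform in the number of faces.
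\end{abstract}

\maketitle

\section{Introduction and background}

\subsection{The KP hierarchy and branched covers}

A connected branched cover of the sphere is described by a transitive tuple of permutations whose product is the identity. Goulden and Jackson~\cite[Theorem~3.1]{gj} formed the generating series that marks the cycle types of two of the permutations, and only the number of cycles of each of the others. They proved that it solves the KP hierarchy. Their theorem extends that of Okounkov~\cite{ok} on double Hurwitz numbers, and rests on the content product solutions of Orlov and Shcherbin~\cite{os}. The series also solves the $2$-Toda hierarchy~\cite{gh}, and KP remains a source of new recurrences for maps~\cite{b}.

There are three natural ways to enlarge the series: record more cycle types, raise the genus of the target, or replace Schur functions by Jack functions. Chapuy and Do\l{}\k{e}ga~\cite{cd} showed that the last of these counts non-oriented covers. It is known that KP itself fails for three full profiles~\cite[Section~5.1]{gj},~\cite{ammn}. On the other hand, for certain special weights the non-oriented series solves a different hierarchy, BKP; see Bonzom, Chapuy and Do\l{}\k{e}ga~\cite{bcd}, who do not expect this for general weights. These results leave open whether the enlarged series satisfy some other system of equations, perhaps of higher order or degree.

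We settle this question for all three enlargements together. In Section~2 we define the series and construct a family of specializations. Section~3 contains our main result, Theorem~\ref{main}. In the range of the Goulden--Jackson theorem, KP accounts for \emph{every} equation in one set of variables. Outside that range the partial derivatives are algebraically independent. Theorem~\ref{hyp} gives independence also for hypermaps counted by all three degree distributions, with no auxiliary branch points.

Section~4 concerns the principal application in~\cite{gj}, the recurrence for the number $T(n,g)$ of rooted triangulations of genus $g$ with $2n$ faces. For fixed $g$ the asymptotics of $T(n,g)$ are known~\cite{g1,bgr}. For $g$ proportional to $n$, Budzinski and Louf~\cite{bl} found $T(n,g)$ up to a factor $e^{o(n)}$. Gao~\cite{g2} found it up to a constant factor when $(n-2g)/\log n$ stays in a compact subinterval of $(0,2)$. Elvey Price, Fang, Louf and Wallner~\cite{eflw} treated the linear recurrence for one-face maps in all regimes, and left an asymptotic equivalent for $T(n,g)$, with $g/n$ tending to a limit in $(0,\frac12)$, as their Conjecture~27. Theorem~\ref{tri} determines the equivalent in that range, and in every other range with $g\to\infty$.

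\subsection{The Pl\"ucker relations}

Let $\bp=(p_1,p_2,\ldots)$, and regard symmetric functions as polynomials in the power sums $p_i$. For a series $\tau$, write
\[
\tau(\bp+\bt)=\sum_\mu\pi_\mu\,s_\mu(\bt).
\]
Each $\pi_\mu$ is a linear combination of partial derivatives of $\tau$. By Sato's theorem (see~\cite{mjd}), $\log\tau$ solves the KP hierarchy if and only if the $\pi_\mu$ satisfy the Pl\"ucker relations. We call these quadratic equations in $\tau$ the \emph{KP equations}. Those among the $\pi_\mu$ with $\mu\subseteq(N^N)$ generate the ideal of all relations among the maximal minors of an $N\times2N$ matrix.

\subsection{Jack symmetric functions}

The following facts are standard~\cite[Section~VI.10]{m},~\cite{s}. Fix $\al>0$ and put $\ta=1/\al$. With $a$ and $l$ the arm and leg of a cell, let
\[
c_\la=\prod(\al a+l+1),\qquad c'_\la=\prod(\al a+l+\al),\qquad j_\la=c_\la c'_\la .
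\]
The Jack functions have normalizations $J_\la=c_\la P_\la=c'_\la Q_\la$. When $\al=1$ we have $P_\la=Q_\la=s_\la$. Conjugation of partitions gives
\begin{equation}\label{dual}
J^{(\al)}_\la(\bp)=(-\al)^{|\la|}J^{(1/\al)}_{\la'}(-\bp/\al),\qquad j^{(\al)}_\la=\al^{2|\la|}j^{(1/\al)}_{\la'}.
\end{equation}
If $\la$ has at most $N$ parts and $x_i=\la_i-\ta(i-1)$, the hook products telescope to
\begin{equation}\label{hooks}
\begin{split}
c_\la&=\al^{|\la|}\prod_{i=1}^N\frac{\Gamma(x_i+\ta N)}{\Gamma(\ta)}\prod_{i<j}\frac{\Gamma(x_i-x_j)}{\Gamma(x_i-x_j+\ta)},\\
c'_\la&=\al^{|\la|}\prod_{i=1}^N\Gamma(x_i+\ta N+1-\ta)\prod_{i<j}\frac{\Gamma(x_i-x_j+1-\ta)}{\Gamma(x_i-x_j+1)}.
\end{split}
\end{equation}

Define $g_n$ by $\sum_n g_n(\bp)z^n=\exp(\ta\sum_ip_iz^i/i)$. The values $g_1,g_2,\ldots$ may be prescribed freely, and the first $N$ of them determine, and are determined by, $p_1,\ldots,p_N$. The products $g_\mu=\prod_i g_{\mu_i}$ form the basis dual to the monomial basis, and $(Q_\la)$ is dual to $(P_\la)$. Hence, in the dominance order,
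\begin{equation}\label{Qg}
Q_\la=\sum_{\mu\ge\la}a_{\la\mu}\,g_\mu,\qquad a_{\la\la}=1 .
\end{equation}

\begin{pro}\label{rat}
Fix $\be\in\bbZ^N$ with sum $0$. For partitions $\la$ with $N$ parts and with $\la_1-\la_2,\ldots,\la_{N-1}-\la_N,\la_N$ sufficiently large, $a_{\la,\la+\be}$ is given by a rational function of $\la$ that is regular at these points. If $\al=1$ it is constant.
\end{pro}

\begin{proof}
The matrix $(a_{\la\mu})$ is the inverse transpose of the unitriangular matrix $(u_{\mu\la})$ of monomial coefficients of the $P_\mu$. The Laplace--Beltrami equation for $P_\mu$ reads
\[
(E_\mu-E_\la)u_{\mu\la}=\sum_{i<j}\sum_{d\ge1}(\la_i-\la_j+2d)\,u_{\mu,\la+d(\epsilon_i-\epsilon_j)},
\]
where the $\epsilon_i$ are unit vectors, $E_\la=\sum_i\bigl(\al\binom{\la_i}2-(i-1)\la_i\bigr)$, and $E_\mu>E_\la$ for $\mu>\la$. When the gaps are large, the dominance interval $[\la,\la+\be]$ is the translate by $\la$ of a fixed finite set. Recursion on this set, followed by inversion, gives rationality. The last assertion is the Jacobi--Trudi formula.
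\end{proof}

\section{Sparse specializations of content product series}

\subsection{The series}

Let $h\ge0$ and $k\ge1$ be integers, and let $\bp^1,\ldots,\bp^k$ be sets of variables. Write
\[
G(z)=\prod_{i\ge1}(1+u_iz)=1+\sum_{j\ge1}e_jz^j,
\]
so that the $e_j$ are independent indeterminates. Define
\begin{equation}\label{series}
\tau=\sum_\la j_\la^{\,h-1}\prod_{a=1}^kJ_\la(\bp^a)\prod_{(i,j)\in\la}G\bigl(\al(j-1)-(i-1)\bigr),\qquad B^{(\al)}_{h,k}=\log\tau .
\end{equation}

For $\al=1$, the Frobenius character formula shows that $B^{(1)}_{h,k}$ counts the transitive solutions in $\mathfrak S_d$ of
\[
\si_1\cdots\si_k\,\pi_1\pi_2\cdots[\xi_1,\eta_1]\cdots[\xi_h,\eta_h]=1 .
\]
A solution has weight $1/d!$, times $p^a_i$ for each $i$-cycle of $\si_a$, times $\prod_iu_i^{d-l(\pi_i)}$, where $l$ counts cycles. Thus $B^{(1)}_{0,2}$ is the series of~\cite[Theorem~3.1]{gj}. The series of~\cite{cd} is $B^{(\al)}_{0,2}$, and $\al=2$ is the non-oriented case.

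An \emph{equation} for $B=B^{(\al)}_{h,k}$ is a polynomial relation among finitely many partial derivatives of $B$ with respect to the $p^a_i$, with coefficients that are complex polynomials in the $p^a_i$ and $e_j$.

Throughout this section we assume $\al\ge1$, and fix an equation that involves only derivatives of positive order. Give $t_i^a$ degree $i$, and let $\cJ$ be the algebra of polynomials in $\bt^1,\ldots,\bt^k$, truncated above degree $N$ in each set of variables. The \emph{jet} of a series $f$ at $\bp=(\bp^1,\ldots,\bp^k)$ is the image of $f(\bp+\bt)$ in $\cJ$. For large $N$, multiplying the equation by a power of $\tau$ turns it into
\begin{equation}\label{Theta}
\Theta(\text{jet of }\tau)=0 .
\end{equation}
Here $\Theta$ is a homogeneous polynomial on $\cJ$ whose coefficients involve only the \emph{low variables} $p^a_i,e_i$ with $i\le N$. Since the truncated exponential and logarithm are mutually inverse, $\Theta=0$ only if the equation is trivial. We now give the low variables arbitrary fixed complex values.

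\subsection{Sparse partitions}

Take $R\ge1$, and divide $\{1,\ldots,RN\}$ into consecutive \emph{blocks} $I_1,\ldots,I_R$ of size $N$. Let $i(s)\in\{1,\ldots,N\}$ be the position of $s$ in its block. Call $m\in\bbZ^{RN}$ \emph{sparse} if
\[
m_s>N\sum_{t>s}m_t+K\qquad\text{for all }s,
\]
where $K\ge4N^2$ is a constant that we enlarge when necessary. Sparse vectors are Zariski dense. Put $x_s=m_s-\ta(i(s)-1)$.

Call $I=\{s_1<\cdots<s_N\}$ \emph{admissible} if the numbers $\la_i=x_{s_i}+\ta(i-1)$ are integers. They then form a partition $\la(I)$. Neither admissibility nor the differences $\la_i-m_{s_i}$ depend on $m$, and $|\la_i-m_{s_i}|<N$. Each block is admissible, with $\la_i=m_{s_i}$.

Choose complex constants $\xi^a_{s,d}$ for $|d|\le2N$. Extend the low variables to a point $\bp$ by requiring
\begin{equation}\label{base}
g_{m_s+d}(\bp^a)=\xi^a_{s,d}\quad(|d|\le2N),\qquad g_n(\bp^a)=0\quad\text{for all other }n>N .
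\end{equation}
Let $v_I(m)\in\cJ$ be the jet of $\prod_aQ_{\la(I)}(\bp^a)$ at this point, and let
\[
\phi(x)=\left(\frac{\Gamma(x)}{\Gamma(x+\ta)}\right)^{h-1}\left(\frac{\Gamma(x+1-\ta)}{\Gamma(x+1)}\right)^{h-1+k}.
\]
The next result uses the content product to discard all partitions except the $\la(I)$.

\begin{pro}\label{select}
For all sparse $m$ and all $\rho\in\bbC^{RN}$,
\begin{equation}\label{key}
\Theta\Biggl(\sum_{I\ \mathrm{admissible}}\ \prod_{s\in I}\rho_s\prod_{\substack{s,t\in I\\ s<t}}\phi(x_s-x_t)\;v_I(m)\Biggr)=0 .
\end{equation}
\end{pro}

\begin{proof}
Let $M=m_1+N$, and let $\rho$ be a nowhere zero function on $\mathbb R$ that equals $1$ on $(-\infty,1]$. By Hermite interpolation there is a polynomial $G$ with the given $e_1,\ldots,e_N$, with $G(-N)=G(\al M)=0$, and with
\[
G(\al x)=\rho(x+1)/\rho(x)\qquad\text{for }x=j-1-\ta(i-1),\quad 1\le i\le N,\quad 1\le j\le M .
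\]
The condition at $x=0$ is $G(0)=1$, as it must be. The content product in~(\ref{series}) now vanishes unless $\la\subseteq(M^N)$, and then it equals $\prod_{i=1}^N\rho(\la_i-\ta(i-1))$. So $\tau$ is a polynomial, and we may evaluate~(\ref{Theta}) at the point~(\ref{base}).

The result is a polynomial identity in finitely many values of $\rho$ on $(1,\infty)$. Set all of them to zero except the $\rho_s=\rho(x_s)$. Then $\tau$ has degree at most $N$ in the $\rho_s$, and its part of degree $N$ is the sum over the $\la(I)$. Since $\Theta$ is homogeneous, it vanishes on the jet of this part. By~(\ref{hooks}), the factor $j_\la^{h-1}(c'_\la)^k$ for $\la=\la(I)$ is $\prod\phi(x_s-x_t)$, multiplied by a constant and by one nonzero factor for each $s\in I$ that depends only on $x_s$. Absorb these factors into the $\rho_s$.
\end{proof}

\begin{pro}\label{basis}
The vectors $v_I(m)$ are rational functions of $m$, regular at sparse points, and they are constant if $\al=1$. If $R=\dim\cJ$, the $\xi^a_{s,d}$ can be chosen so that $v_{I_1}(m),\ldots,v_{I_R}(m)$ is a basis of $\cJ$ for every sparse $m$.
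\end{pro}

\begin{proof}
The jet of $g_n(\bp^a)$ is $\sum_{j\le N}g_{n-j}(\bp^a)g_j(\bt^a)$. It vanishes unless $n\le2N$ or $|n-m_s|\le3N$ for some $s$. Suppose that $g_\mu$ occurs in~(\ref{Qg}) for $\la=\la(I)$ and has a nonzero jet. Let $n_s$ of its parts be within $3N$ of $m_s$. Since $\mu$ has at most $N$ parts and $|\mu|=|\la|$,
\[
\Bigl|\sum_s(n_s-\mathbf 1_{s\in I})\,m_s\Bigr|\le4N^2 .
\]
Sparseness forces $n_s=\mathbf 1_{s\in I}$ for all $s$. Thus $\mu=\la+\be$ with $|\be_i|\le4N$. For each such $\be$ the jet of $g_{\la+\be}$ is independent of $m$, so the first assertion follows from Proposition~\ref{rat}.

Now index the blocks by the $k$-tuples $(\nu^1,\ldots,\nu^k)$ of partitions of size at most $N$. For $s$ in the block with this index, put $\xi^a_{s,d}=1$ if $d=-\nu^a_{i(s)}$, and $\xi^a_{s,d}=0$ otherwise. For this block $I$, with $\la=\la(I)$,
\[
v_I(m)=\prod_{a=1}^k\sum_\be a_{\la,\la+\be}\,g_{\nu^a+\be}(\bt^a).
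\]
Here $\be$ has nonnegative partial sums. If $\be\ne0$, then either $\nu^a+\be$ has a negative entry and contributes nothing, or its decreasing rearrangement strictly dominates $\nu^a$. So these vectors are unitriangular with respect to the basis $\prod_ag_{\nu^a}(\bt^a)$ of $\cJ$.
\end{proof}

\subsection{Independence of the pair factors}

The following is a version of the familiar linear independence of dissimilar hypergeometric terms (see~\cite{pwz}).

\begin{pro}\label{indep}
If $\al>1$, the functions $A_{st}=\phi(x_s-x_t)$, $s<t$, on sparse vectors are algebraically independent over $\bbC(m)$.
\end{pro}

\begin{proof}
Suppose that $\sum_nf_n(m)A^n=0$, where the $A^n=\prod A_{st}^{n_{st}}$ are distinct monomials and the $f_n$ are nonzero polynomials. Take the number of terms to be minimal, over all choices of $K$. There are at least two terms, since $A_{st}>0$. Choose two exponents $n,n'$ that occur, and $s<t$ with $n_{st}\ne n'_{st}$.

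The shift $m\mapsto m+\epsilon_s$ multiplies $A^n$ by a rational function $\psi_n$, because
\begin{equation}\label{shift}
\frac{\phi(x+1)}{\phi(x)}=\left(\frac{x}{x+\ta}\right)^{h-1}\left(\frac{x+1-\ta}{x+1}\right)^{h-1+k}.
\end{equation}
By minimality the shifted relation is proportional to the original one, so
\[
\psi_n\,\frac{f_n(m+\epsilon_s)}{f_n(m)}=\psi_{n'}\,\frac{f_{n'}(m+\epsilon_s)}{f_{n'}(m)} .
\]
Add up the orders of vanishing of each side along the hyperplanes $x_s-x_t=j$, $j\in\bbZ$. Each quotient of polynomials contributes $0$, since the shift permutes these hyperplanes. As $0<\ta<1$, the orders of~(\ref{shift}) at the integers add up to $-k$. Hence $-kn_{st}=-kn'_{st}$, a contradiction.
\end{proof}

\section{Differential equations for branched covers and the main result}

\subsection{The dichotomy}

We can now decide which of the series~(\ref{series}) satisfy an equation.

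\begin{thm}\label{main}
Let $\al>0$, $h\ge0$ and $k\ge1$.
\begin{enumerate}
\item[(i)] If $\al=1$, $h=0$ and $k\le2$, then $B^{(\al)}_{h,k}$ solves the KP hierarchy in $\bp^1$. Conversely, every equation among its derivatives of positive order with respect to $\bp^1$, once multiplied by a power of $\tau$, lies in the ideal generated by the KP equations.
\item[(ii)] In every other case, $B^{(\al)}_{h,k}$ and all of its partial derivatives with respect to $\bp^1,\ldots,\bp^k$, mixed derivatives included, are algebraically independent over the field $\bbC(\bp^1,\ldots,\bp^k,e_1,e_2,\ldots)$.
\end{enumerate}
\end{thm}

\begin{proof}
\emph{Part} (i). The first statement is~\cite[Theorem~3.1]{gj}, with $\bp^2=(1,0,0,\ldots)$ when $k=1$. For the converse, $\Theta$ is a polynomial in the coefficients $\pi_\mu$ of the $s_\mu(\bt^1)$, $|\mu|\le N$. Take $R=1$ and $\la=\la(I_1)$. If $k=2$, take $\xi^2_{s,d}=\delta_{d,0}$, so that $s_\la(\bp^2)=1$. Proposition~\ref{select} then says that $\Theta$ vanishes at
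\[
\pi_\mu=s_{\la/\mu}(\bp^1)=\det\bigl(\xi^1_{i,\,j-\mu_j-i}\bigr)_{1\le i,j\le N}.
\]
These are maximal minors of the arbitrary $N\times2N$ matrix $(\xi^1_{i,c-i})$, where $-N<c\le N$. So $\Theta$ lies in the Pl\"ucker ideal. This holds for all values of the low variables, and therefore for the coefficient in $\Theta$ of each monomial in them.

\smallskip
\emph{Part} (ii). By~(\ref{dual}), the series with parameters $\al$ and $1/\al$ differ by a rescaling of the $p_i^a$ and $e_j$. So we may assume $\al\ge1$. First consider an equation among derivatives of positive order. Choose $R$ and $\xi$ as in Proposition~\ref{basis}. We remove from~(\ref{key}) every term in which $I$ is not a block.

\emph{Case 1: $\al=1$.} Here $\phi(x)=x^{-(2h-2+k)}$, and $2h-2+k>0$ by hypothesis. The $v_I$ are constant, so~(\ref{key}) is an identity of rational functions of the $x_s$. It therefore holds for all distinct complex $x_s$. Put $x_s=-rT-i(s)$ for $s\in I_r$, and let $T\to\infty$. If $I$ meets two blocks, its pair factors have product tending to $0$. If $I$ is a block, their product is a nonzero constant.

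\emph{Case 2: $\al>1$.} By Propositions~\ref{basis} and~\ref{indep}, identity~(\ref{key}) remains true when the $\phi(x_s-x_t)$ are replaced by independent indeterminates. Fix a sparse $m$, and set the indeterminate for $(s,t)$ to $1$ if $s$ and $t$ are in the same block, and to $0$ otherwise.

The products $\prod_{s\in I_r}\rho_s$ are arbitrary, so in both cases $\Theta$ vanishes on the span of $v_{I_1},\ldots,v_{I_R}$, which is $\cJ$. The values of the low variables were also arbitrary, so the equation is trivial.

Finally, suppose that $B$ itself is algebraic over a field generated by the variables and finitely many derivatives of positive order. Choose $n$ so that $\partial B/\partial p^1_n$ is not one of the generators, and differentiate the minimal polynomial of $B$ with respect to $p^1_n$. This makes $\partial B/\partial p^1_n$ algebraic over the variables and the other derivatives of positive order, which we have just shown to be impossible.
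\end{proof}

The theorem concerns equations with finitely many terms, so it does not conflict with cut-and-join equations. It also concerns indeterminate $u_i$, as does the theorem of~\cite{gj}. Special weights can satisfy further equations, as the examples in~\cite{bcd} show.

\subsection{Hypermaps}

Setting every $u_i$ to $0$ in $B^{(1)}_{0,3}$ gives the series for hypermaps by vertex, hyperedge and face degrees. Even this specialization has no equation in one set of variables.

\begin{thm}\label{hyp}
For $h\ge0$ and $k\ge3$, the partial derivatives of $B^{(1)}_{h,k}\big|_{G=1}$ with respect to $\bp^1$ are algebraically independent over $\bbC(\bp^1)$.
\end{thm}

\begin{proof}
Putting $\bp^a=(1,0,0,\ldots)$ for $a>3$ reduces us to $k=3$. As above, it is enough to treat derivatives of positive order. Form $\Theta$ as before, with jets in $\bp^1$ only. Let $m_1,\ldots,m_R$ be large and widely separated multiples of $N$, and choose $\bp^1$ as in~(\ref{base}). Let $\bp^2$ be the power sums of the $N$th roots of unity, so that only partitions with at most $N$ parts survive. Define $\bp^3$ by $\sum_ng_n(\bp^3)z^n=1+\sum_s\rho_sz^{m_s}$.

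With $\ell_j=\la_{N-j}+j$ for $0\le j<N$, we have
\[
s_\la=\det(g_{\ell_j-i})_{0\le i,j<N},\qquad c_\la=\prod_j\ell_j!\Big/\prod_{i<j}(\ell_j-\ell_i).
\]
So $\tau$ has degree at most $N$ in the $\rho_s$. Its part of degree $N$ is
\[
\sum_{f}\ \prod_j\rho_{f(j)}\,(\ell_j!)^{2h+1}\prod_{i<j}(\ell_j-\ell_i)^{-2h-1}\,\det\bigl(g_{\ell_j-i}(\bp^1)\bigr),
\]
summed over all $f\colon\{0,\ldots,N-1\}\to\{1,\ldots,R\}$, where now $\ell_j=m_{f(j)}+j$. Indeed, reordering the $\ell_j$ affects $2h+4$ alternating factors and so introduces no sign, and the quotient of alternants for $\bp^2$ equals $1$ because $\ell_j\equiv j\pmod N$.

The polynomial $\Theta$ vanishes on the jet of this sum. Absorb $(m_s!)^{2h+1}$ into $\rho_s$. The jets of the determinants do not depend on $m$, so we have a rational identity in $m$. Put $m_s=sT$, divide the sum by $T^{(2h+1)\binom N2}$, and let $T\to\infty$. Only the constant maps $f$ survive. Hence $\Theta$ vanishes on the span of the $R$ vectors with coordinates
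\[
\pi_\mu=\det\bigl(\xi^1_{s,\,j-\mu_j-i}\bigr)_{1\le i,j\le N},\qquad|\mu|\le N .
\]
These coordinates are linearly independent polynomials in the $\xi^1_{s,d}$, since the substitution $\xi^1_{s,d}=g_{n+d}$, with $n$ large, turns them into the distinct Schur functions $s_{(n-\mu_N,\ldots,n-\mu_1)}$. For suitable $R$ and $\xi$ the vectors therefore span all jets, and $\Theta=0$.
\end{proof}

\section{Triangulations of large genus}

The notation in this section is independent of that used above. Triangulations are orientable and rooted, and may have loops and multiple edges.

\subsection{The asymptotic formula}

A triangulation counted by $T(n,g)$ has $v=n+2-2g$ vertices. For $0<w<1$ put
\[
\Lambda=\log\frac{1+w}{1-w},\qquad D=3-3w^2+2w^4,\qquad z=\frac{1-w^2}{4(3-2w^2)^{3/2}} .
\]
For $g\ge2$ and $v\ge1$, we shall see that there are unique $x>0$ and $w$ with
\begin{equation}\label{saddle}
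\frac nx=\frac{2w(3-2w^2)}{3(1-w^2)},\qquad\qquad\frac vx=\Lambda .
\end{equation}
The resulting relation between $z$ and $v/n$ is the one found in~\cite{bl}. Let $\Gamma^*(t)=\Gamma(t)\sqrt{t/2\pi}\,(e/t)^t$, which tends to $1$ as $t\to\infty$.

\begin{thm}\label{tri}
As $g\to\infty$, uniformly in $n\ge2g-1$,
\begin{equation}\label{formula}
T(n,g)\sim\sqrt{\frac{3(1-w^2)(3-2w^2)}{2\pi^3x\,(D\Lambda-6w+4w^3)}}\ \cdot\ \frac{(x/e)^{2g-2}\,z^{-n}}{\Gamma^*(x)\,\Gamma^*(v)} .
\end{equation}
\end{thm}

For example, $T(7,4)=56581525$, and the right side is about $5.8\times10^7$.

The proof occupies the rest of the paper. We estimate the genus polynomial at a real point by comparing it with an approximate solution of the recurrence, and extract a coefficient by a local limit theorem. Checking an approximate solution by means of a random walk is an idea used for linear recurrences in~\cite{eflw}. Below, $c$ and $C$ are positive absolute constants that may change from line to line, and $X\asymp Y$ means $cY\le X\le CY$.

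\subsection{The recurrence and fixed genus}

Put $f(n,g)=(3n+2)T(n,g)$ for $n\ge1$. Let $f(-1,0)=\frac12$ and $f(0,0)=2$, and let all other values be $0$. The recurrence of~\cite[Section~5.3]{gj} states that, for $n\ge1$,
\begin{equation}\label{GJ}
\frac{n+1}{4(3n+2)}f(n,g)=n(3n-2)f(n-2,g-1)+\sum_{i+j=n-2}\ \sum_{h=0}^gf(i,h)f(j,g-h).
\end{equation}

Let $z_c=1/(12\sqrt3)$, $\varphi_g(n)=z_c^nf(n,g)$ and $q_k=24z_c^kf(k-2,0)$. The classical planar formula is $T(n,0)=2^{2n+1}(3n)!!/((n+2)!\,n!!)$. By Lagrange inversion it gives $\Pi(t):=\sum_{k\ge1}q_kt^k=12R(z_ct)$, where $R(z)=z(1-8R(z))^{-1/2}$. So, with $s=\log(z_c/z)$,
\begin{equation}\label{gamma}
\ga:=1-\Pi(e^{-s})=\frac{w^2}{3-2w^2}.
\end{equation}
In particular $1-\Pi(t)\sim\sqrt{2(1-t)/3}$ as $t\to1$. All $q_k$ are positive. Write $\langle\be\rangle_n=[t^n](1-t)^{-\be}$. Singularity analysis for simple varieties of trees~\cite{fs} gives
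\[
q_k\sim\frac{k^{-3/2}}{\sqrt{6\pi}},\qquad K_n:=[t^n]\frac1{1-\Pi(t)}\sim\sqrt{\tfrac32}\,\langle\tfrac12\rangle_n .
\]
For $g\ge1$, recurrence~(\ref{GJ}) becomes
\begin{multline}\label{phi}
\Bigl(1+\frac1{3n+2}\Bigr)\varphi_g(n)=\frac{n(3n-2)}{36}\varphi_{g-1}(n-2)+\sum_{k\ge1}q_k\varphi_g(n-k)\\
+\frac1{36}\sum_{0<h<g}\ \sum_{i+j=n-2}\varphi_h(i)\varphi_{g-h}(j),
\end{multline}
where $\varphi_0(n-2)=18q_n$.

We use one result on the first Painlev\'e equation~\cite{k,glm}. If $a_0=-1$ and
\[
a_g=\frac{(5g-4)(5g-6)}{48}a_{g-1}+\frac12\sum_{0<h<g}a_ha_{g-h},
\]
then
\begin{equation}\label{PI}
a_g\sim\frac{3^{1/4}}{2\pi^{3/2}}\Bigl(\frac{8\sqrt3}5\Bigr)^{\frac12-2g}\Gamma(2g-\tfrac12).
\end{equation}
The next result adds a uniform bound to the known fixed genus asymptotics~\cite{g1,bgr}.

\begin{pro}\label{fixed}
Let $\be_g=(5g-1)/2$ and $c_g=6\sqrt6\,(3/2)^{g/2}a_g$. For each $g\ge1$ we have $\varphi_g(n)\sim c_gn^{\be_g-1}/\Gamma(\be_g)$ as $n\to\infty$. For all $n,g\ge1$ we have $\varphi_g(n)\le C^gn^{\be_g-1}/\sqrt{g!}$.
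\end{pro}

\begin{proof}
By~(\ref{phi}), $\varphi_g$ is the convolution of $(K_n)$ with the sum of the first and third terms on the right, minus $\varphi_g(n)/(3n+2)$. Omitting this negative term gives an upper bound. Convolution of the sequences $\langle\be\rangle$ adds their indices, and $n^2\langle\be\rangle_{n-2}\le\be(\be+1)\langle\be+2\rangle_n$ for $\be\ge2$. By induction, $\varphi_g(n)\le d_g\langle\be_g\rangle_n$, where $d_1=C$ and $d_g=C(g^2d_{g-1}+\sum_{0<h<g}d_hd_{g-h})$. The sequence $d_g/g!^2$ is dominated by a sequence of Catalan type, so $d_g\le C^gg!^2$. Also $\langle\be\rangle_n\le(n+\be)^{\be-1}/\Gamma(\be)$, and $\varphi_g(n)=0$ for $n<g$. The bound follows.

The bound shows that the omitted term is of lower order for fixed $g$. The same induction then gives $\varphi_g(n)\sim c_g\langle\be_g\rangle_n$, where $c_1=3/8$ and
\[
c_g=\sqrt{\tfrac32}\Bigl(\tfrac1{12}\be_{g-1}(\be_{g-1}+1)c_{g-1}+\tfrac1{36}\sum_{0<h<g}c_hc_{g-h}\Bigr).
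\]
This is the recurrence for $a_g$, rescaled as stated.
\end{proof}

\subsection{The genus polynomial at a real point}

For $n\ge1$ let $F_n=F_n(x)=\sum_{g\ge1}\varphi_g(n)x^{-2g}$, and let $F_n=0$ for $n\le0$. From~(\ref{phi}),
\begin{multline}\label{F}
\Bigl(1+\frac1{3n+2}\Bigr)F_n=\frac{n(3n-2)}{36x^2}F_{n-2}+\sum_{k\ge1}q_kF_{n-k}\\
+\frac1{36}\sum_{i+j=n-2}F_iF_j+\frac{n(3n-2)}{2x^2}q_n .
\end{multline}
We call the terms on the right, in order, the \emph{handle}, \emph{planar}, \emph{split} and \emph{source} terms. Their \emph{lengths} are $2$, $k$, $\min(i,j)+2$ and $n$.

For now $n$ and $x$ are independent positive real numbers, $w$ is defined by the first equation of~(\ref{saddle}), and a prime denotes $\partial/\partial n$. Put
\[
E=\sqrt{\frac{(1-w^2)(3-2w^2)}D},\qquad S=\int_0^ns\,dn,\qquad W_n=\frac{nE}{x^2}\,e^S,
\]
with $W_n=0$ for $n\le0$. Also put $b=\log(nE)$, $\si=w^4$ and $\nu=n\si$. Direct calculation gives
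\begin{equation}\label{ident}
\frac{n^2e^{-2s}}{12x^2}=\ga,\qquad nw'=wE^2,\qquad ns'=\frac{2\si}D,\qquad S=ns-n+x\Lambda .
\end{equation}
Since $0<E\le1$, the function $w$ increases with $n$ and $w/n$ decreases. The explicit formulas give
\begin{gather*}
w\asymp\min(1,n/x),\qquad E^2\asymp e^{-s}\asymp1-\ga\asymp\min(1,x/n),\qquad\ga\asymp\si^{1/2},\\
s''=O(\si/n^2),\qquad b'=O(1/n),\qquad b''=O(1/n^2),\\
s(n)\ge s(n)-s(n/2)\ge c\si,\qquad S\ge c\nu .
\end{gather*}

The factor $nE$ is chosen for the following reason. Let $M_j=2^j\ga+\sum_kk^jq_ke^{-ks}$. By~(\ref{gamma}),
\[
M_1=2\ga+\frac{d\ga}{ds}=\frac D{w^2(3-2w^2)},\qquad M_2=2M_1-\frac{dM_1}{ds},\qquad M_1s'=\frac{2\ga}n .
\]
Now $nE/x$ is a constant multiple of $e^{2s/3}M_1^{-1/2}(1-w^2)^{1/6}$, and $d\log(1-w^2)/ds=-1/\ga$. Logarithmic differentiation therefore gives
\begin{equation}\label{transport}
\tfrac12M_2s'-M_1b'=\frac{1+2\ga}{3n}.
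\end{equation}

\begin{pro}\label{approx}
Let $x\ge1$ and $\nu\ge\nu_0$, where $\nu_0$ is a large absolute constant. Replace $F$ by $W$ on the right side of~(\ref{F}), and divide by $W_n$. Then:
\begin{enumerate}
\item[(a)] the handle term is $\ga(1+O(1/n))$;
\item[(b)] the planar term of length $k$ is $O(k^{-3/2}e^{-ck\si})$, and is $\asymp k^{-3/2}e^{-ks}$ if $k\le1/\si$;
\item[(c)] the handle and planar terms add up to $1+\frac1{3n+2}+O(\si^{1/2}\nu^{-2})$;
\item[(d)] a split term of length $k$ is $O(\si^{1/2}n^{-2}ke^{-ck\si})$;
\item[(e)] the source term is $O(\si^{1/2}e^{-c\nu})$.
\end{enumerate}
\end{pro}

\begin{proof}
The function $S$ is convex and vanishes at $0$, so $S(n)-S(n-k)\ge kS(n)/n\ge ck\si$. Also $nE\asymp\min(n,\sqrt{nx})$. Hence $W_{n-k}/W_n=O(e^{-ck\si})$ for all $k\ge1$. For $k\le n/2$, Taylor's formula gives $W_{n-k}/W_n=e^{-ks+\eta}$, with
\[
\eta=\tfrac12k^2s'-kb'+O\bigl(k^2n^{-2}(1+k\si)\bigr)=O\bigl(kn^{-1}(1+k\si)\bigr).
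\]
This proves (b). By~(\ref{ident}), the handle term is $\ga\bigl(1-\frac2{3n}+2s'-2b'+O(n^{-2})\bigr)$, which proves (a).

Since $|e^\eta-1-\eta|\le\eta^2\max(1,e^\eta)$, for $k\le n/2$ we have
\[
W_{n-k}/W_n=e^{-ks}\bigl(1+\tfrac12k^2s'-kb'\bigr)+O\bigl(k^2n^{-2}e^{-ck\si}\bigr).
\]
This also holds for $k>n/2$, where the error term dominates the other two terms. The sum in (c) is therefore
\[
\ga+\Pi(e^{-s})-\frac{2\ga}{3n}+\tfrac12M_2s'-M_1b'+O(n^{-2}\si^{-3/2}),
\]
and (c) follows from~(\ref{gamma}) and~(\ref{transport}).

For (d), let $1\le i\le j$ and $i+j=n-2$. Then
\[
S(n-2)-S(j)-S(i)=\int_0^i\bigl(s(j+t)-s(t)\bigr)\,dt\ge ci\si,
\]
because $t\le(j+t)/2$. Also $S(n)-S(n-2)=2s+O(1)$. So $W_iW_j/W_n=O(ix^{-2}e^{-2s}e^{-ci\si})$, and $x^{-2}e^{-2s}=12\ga/n^2$.

The source term is $O(n^{-1/2}E^{-1}e^{-S})$. The factor $n^{-1/2}E^{-1}$ is $O(\si^{1/2}\nu^{-1/2})$ if $n\le x$. It is $O(1)$ if $n>x$, and then $\si\asymp1$. This proves (e).
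\end{proof}

\begin{pro}\label{real}
Let $\kappa=3\sqrt3/(2\pi)$. Then $F_n/W_n\to\kappa$ as $\min(x,\nu)\to\infty$. Moreover, there is an $x_0$ such that $F_n\asymp W_n$ for all $n\ge1$ and $x\ge x_0$.
\end{pro}

\begin{proof}
Put $\rho_n=F_n/W_n$ and $y=n^{5/2}/x^2$.

\emph{The initial range.} Fix $Y\ge1$, and let $x\to\infty$ with $y\le Y$. Then $w\sim n/(2x)$, so $\nu\sim y^2/16$ and $x^2W_n/n\sim e^{y^2/480}$. Also
\[
x^2F_n/n=\sum_{g\ge1}\varphi_g(n)\,n^{1-\be_g}\,y^{g-1}.
\]
By Proposition~\ref{fixed}, $\rho_n\asymp1$ for $y\le1$. By the same proposition and dominated convergence, $\rho_n-\mathcal R(y)\to0$ uniformly for $1\le y\le Y$, where
\[
\mathcal R(y)=e^{-y^2/480}\sum_{g\ge1}\frac{c_g}{\Gamma(\be_g)}y^{g-1}.
\]
Stirling's formula and~(\ref{PI}) give
\[
\frac{c_g}{\Gamma(\be_g)}\sim\frac\kappa2\cdot\frac{480^{-(g-1)/2}}{\Gamma((g+1)/2)} .
\]
Since $\sum_{j\ge0}t^j/\Gamma(1+j/2)\sim2e^{t^2}$ as $t\to\infty$, we have $\mathcal R(y)\to\kappa$. So there is an absolute constant $H\ge2\kappa$ such that $1/H\le\rho_n\le H$ for $y\le Y$, once $x$ is large in terms of $Y$.

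\emph{The induction.} Suppose that $\nu\ge\nu_0$ and that $\rho_j\le H$ for all $j<n$. In Proposition~\ref{approx}, the split terms, the source term and the planar terms with $k>n/2$ add up to $O(\si^{1/2}\nu^{-2})$. Normalizing the remaining terms of~(\ref{F}) gives
\begin{equation}\label{avg}
\rho_n=\sum_{1\le k\le n/2}\omega_k\,\rho_{n-k}+O(\si^{1/2}\nu^{-2}),\qquad\omega_k\ge0,\quad\sum_k\omega_k=1 .
\end{equation}
Moreover $\sum_kk\omega_k\ge c\si^{-1/2}$. This is trivial for $\si\ge\frac12$, and otherwise follows from (b), since then $s=O(\si)$. As $\nu(n-k)\le(1-k/n)\nu$, we obtain
\begin{equation}\label{barrier}
\sum_k\frac{\omega_k}{\nu(n-k)}\ge\frac1\nu+c\,\si^{1/2}\nu^{-2}.
\end{equation}

Choose an absolute constant $A$ so that $A$ times the last term of~(\ref{barrier}) exceeds the error in~(\ref{avg}). Let $0<\varepsilon<\kappa/2$, and put $n_1=(Yx^2)^{2/5}$. If $Y$ is large, and then $x$ is large, the first part of the proof gives
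\[
|\rho_n-\kappa|\le\varepsilon-A/\nu(n)
\]
for $n_1/2\le n\le n_1$. By~(\ref{avg}) and~(\ref{barrier}), this inequality, and with it $\rho_n\le H$, extends inductively to every $n>n_1$. Since $\nu=O(y^2)$, both assertions follow.
\end{proof}

\subsection{A local limit theorem}

Let $\delta=-\frac12x\,\partial/\partial x$ and $V=\delta^2S$. Because $s$ depends only on $n/x$, we have $\delta^jS=2^{-j}\int_0^n(n\,\partial/\partial n)^js\,dn$. From~(\ref{ident}),
\begin{equation}\label{cumul}
\begin{gathered}
\delta S=\tfrac12(n-x\Lambda)\asymp\nu,\qquad V=\frac x4\Bigl(\Lambda-\frac{6w-4w^3}D\Bigr),\\
V'=\frac{3\si(2-w^2)E^2}{D^2}\asymp\si e^{-s},\qquad\delta^3S=O(V).
\end{gathered}
\end{equation}
In particular $c\min(\nu,x)\le V\le C\nu$. Since $V>0$, the product $x\Lambda$ increases with $x$, and it runs from $0$ to $n$. This justifies the definition~(\ref{saddle}).

Let $\mathsf g$ be the random variable with $\bbP(\mathsf g=g)=\varphi_g(n)x^{-2g}/F_n$ for $g\ge1$, and let $\chi_n=\bbE\,e^{it\mathsf g}$.

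\begin{pro}\label{fourier}
If $x_0$ is large enough, then $|\chi_n|\le Ce^{-ct^2V}$ for all $n\ge1$, $x\ge x_0$ and $|t|\le\pi$.
\end{pro}

\begin{proof}
Define a Markov chain as follows. In state $n$, choose a term on the right of~(\ref{F}) with probability proportional to its value, and decrease $n$ by its length. Attach to the step the factor $e^{it}$ for a handle or source term, $1$ for a planar term, and $\chi_{\min(i,j)}$ for a split term. Put $\chi_0=1$. If the chain starts at $n$ and is stopped in state $n^*$, then~(\ref{F}), applied at $xe^{-it/2}$, gives
\[
\chi_n=\bbE[\Omega\,\chi_{n^*}],
\]
where $\Omega$ is the product of the factors. Note that $|\Omega|\le1$.

Define $n_0$ by $\nu(n_0)=32\nu_0$, and let $U(n)=\max(V(n)-V(n_0),0)$. Since $V(n_0)=O(1)$, it is enough to prove that $|\chi_n|\le e^{-\eta t^2U(n)}$ for a small absolute constant $\eta>0$. This is trivial for $n\le n_0$. For $n>n_0$ we use induction.

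Put $\ell=\lfloor e^s\rfloor$. Then $\ell=O(\nu)$, and $\ell\le n/4$ when $x_0$ and $\nu_0$ are large. Stop the chain at its first state $n^*\le n-2\ell$. There are at most $2\ell$ steps. All start in $[n/2,n]$, where Proposition~\ref{approx} applies, and where $\si$ and $e^s$ vary by bounded factors.

A step of length $k$ decreases $U$ by an amount $\Delta$ satisfying
\[
\Delta\le Ck\si\qquad\text{and}\qquad\Delta\le Ck\si(1+k\si)/\ell .
\]
The second bound follows from~(\ref{cumul}) for $k\le n/4$, and from the first bound and $\ell=O(\nu)$ otherwise. By Propositions~\ref{approx} and~\ref{real}, a handle step has probability $O(\si^{1/2})$, a planar or split step of length $k$ has probability $O(k^{-3/2}e^{-ck\si})$, and the source step has probability $O(\si^{1/2}e^{-c\nu})$. For small $\eta$, each step therefore satisfies $\bbE\,e^{\eta t^2\Delta}\le1+C\eta t^2\si^{1/2}/\ell$, conditionally on the past. Hence
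\begin{equation}\label{cost}
\bbE\,e^{\eta t^2(U(n)-U(n^*))}\le1+C\eta t^2\si^{1/2},
\end{equation}
with $C$ independent of $\eta$.

Let $P_1$ be the probability that the path consists of $\ell$ handle steps. Let $P_2$ be the probability that it consists of $\ell-1$ handle steps and two planar steps of length $1$, in any of the $\binom{\ell+1}2$ orders. We claim that $P_1,P_2\ge c\si^{1/2}$. Along such a path the ratios of the $F_j$ telescope, so replacing $F$ by $W$ changes its probability by a bounded factor. A planar step of length $1$ then has weight $\asymp1/\ell$, and a handle step from $j$ has weight $\ga(j)(1+O(1/n))$. If $\ell=1$, the claim follows from $\ga\asymp\si^{1/2}$. If $\ell\ge2$, then $\ga(j)\ge\max(c,1-C/\ell)$, and so $P_1,P_2\ge c$.

Both kinds of path end at $n-2\ell$, with $\Omega=e^{i\ell t}$ and $\Omega=e^{i(\ell-1)t}$ respectively. Also
\[
|P_1e^{it}+P_2|\le P_1+P_2-ct^2\min(P_1,P_2).
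\]
Together with~(\ref{cost}) and the induction hypothesis, this gives
\[
|\chi_n|\,e^{\eta t^2U(n)}\le1+C\eta t^2\si^{1/2}-ct^2\si^{1/2},
\]
which is at most $1$ for small $\eta$.
\end{proof}

\subsection{Triangulations with few vertices}

When $x$ is bounded we need a separate estimate. In part of this range, Gao~\cite{g2} obtained it from~(\ref{GJ}) up to a constant factor. Here the implied constants may depend on the bound for $v/\log n$ or for $|t|$.

\begin{pro}\label{few}
Let $L=\log(6n)$. If $n\to\infty$ and $1\le v=O(L)$, then
\[
T(n,g)\sim\frac{6^nn!}{\pi n}\cdot\frac{L^v}{v!\,\Gamma(v/L)} .
\]
\end{pro}

\begin{proof}
Let $y_n(t)=(6^nn!)^{-1}\sum_gf(n,g)t^{n+2-2g}$, with $t$ in a fixed disc about $0$. Glue the sides of $2n$ labelled oriented triangles by a uniformly random pairing, and let $\mathsf v$ be the number of vertices. There are $T(n,g)\,9^n(2n)!/(6n)$ connected pairings of genus $g$. So, by Stirling's formula,
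\begin{equation}\label{glue}
y_n(t)=(1+o(1))\,\frac{9n}\pi\,\bbE\bigl[t^{\mathsf v}\mathbf 1_{\mathrm{connected}}\bigr].
\end{equation}
For an $N\times N$ standard Gaussian Hermitian matrix $X$, Wick's formula gives
\[
(6n-1)!!\;\bbE\,N^{\mathsf v}=\bbE(\operatorname{tr}X^3)^{2n}\le\bbE(\operatorname{tr}X^2)^{3n}=\prod_{j=0}^{3n-1}(N^2+2j).
\]
Taking $N\ge|t|$ shows that $y_n$ grows at most polynomially in $n$.

For $n\ge2$, recurrence~(\ref{GJ}) reads
\[
y_n=\frac{9n^2-4}{9n^2-9}\,y_{n-2}+\frac{2(3n+2)t}{3n(n+1)}\,y_{n-1}+\frac{3n+2}{9n(n^2-1)}\sum_{i=0}^{n-2}\binom{n-2}i^{-1}y_iy_{n-2-i}.
\]
The binomial coefficient is at least $2^i$ for $i\le(n-2)/2$. With the polynomial bound, this gives
\[
y_n=y_{n-2}+\frac{2t}ny_{n-1}+O\Bigl(n^{-2}\max_{j<n}|y_j|\Bigr).
\]
Put $Z_n(t)=y_n+(1-t/n)y_{n-1}$. Then $Z_n=(1+t/n)Z_{n-1}$, up to an error of the same size. Since $y_n(-t)=(-1)^ny_n(t)$,
\[
Z_n(t)+(-1)^nZ_n(-t)=2y_n-\frac{2t}ny_{n-1},\qquad Z_n(t)-(-1)^nZ_n(-t)=2y_{n-1}.
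\]
Let $r=|\operatorname{Re}t|$. It follows that $\max_{j\le n}|Z_j(\pm t)|$ grows by a factor of at most $1+r/n+O(n^{-2})$ at step $n$. So $y_n=O(n^r)$, and
\[
n^{-t}Z_n-(n-1)^{-t}Z_{n-1}=O(n^{r-\operatorname{Re}t-2}).
\]
Summing, for $\operatorname{Re}t>-\frac14$ we get $Z_n(t)=A(t)n^t+O(n^{r-1})$, with $A$ analytic. For $\operatorname{Re}t\le-\frac14$ we get $Z_n(t)=O(n^{r-1/2})$.

To identify $A$ we use results of Chmutov and Pittel~\cite[Theorems~3.1 and~4.1]{cp}. The random surface is connected with probability $1-O(1/n)$. The law of $\mathsf v$ is within $O(1/n)$, in total variation, of that of the number of cycles of a uniform permutation of $6n$ points with the appropriate parity. For $|t|=1$ and $\operatorname{Re}t>\frac12$, the expectation in~(\ref{glue}) is therefore
\[
\binom{6n+t-1}{6n}\pm\binom{6n-t-1}{6n}+O(1/n)\sim\frac{(6n)^{t-1}}{\Gamma(t)} .
\]
Hence $A(t)=3\cdot6^t/(\pi\Gamma(t))$ on this arc, and so throughout its domain. On the whole disc we now have
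\[
y_n(t)=\frac3{2\pi}\Bigl(\frac{e^{Lt}}{\Gamma(t)}+(-1)^n\frac{e^{-Lt}}{\Gamma(-t)}\Bigr)+O(n^{r-1/2}).
\]

The two main terms contribute equally to the coefficient of $t^v$, since $v\equiv n\pmod2$. Write $1/\Gamma(1+t)=\sum_i\la_it^i$. By dominated convergence,
\[
[t^v]\frac{e^{Lt}}{\Gamma(t)}=\frac{L^{v-1}}{(v-1)!}\sum_{i\ge0}\la_i\frac{(v-1)\cdots(v-i)}{L^i}\sim\frac{L^v}{v!\,\Gamma(v/L)} .
\]
By Cauchy's inequality on $|t|=v/L$, the error term contributes $O((eL/v)^vn^{-1/2})$, which is negligible in comparison.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{tri}]
Choose $x$ by~(\ref{saddle}). Then $\delta S=g-1$, so $\nu\asymp g\to\infty$, and $S=ns-(2g-2)$. The square root in~(\ref{formula}) equals $\kappa E/(3\sqrt{2\pi V})$. By passing to subsequences, it is enough to consider two cases.

\emph{Case 1: $x\to\infty$.} Then $V\to\infty$. For real $t$ we have $\bbE\,e^{t\mathsf g/\sqrt V}=F_n(xe^{-t/(2\sqrt V)})/F_n(x)$. Apply Proposition~\ref{real}, together with~(\ref{cumul}) and $\delta\log E=O(1)$. The moment generating function of $(\mathsf g-g)/\sqrt V$ tends to $e^{t^2/2}$, so its characteristic function tends to $e^{-t^2/2}$. Proposition~\ref{fourier} permits dominated convergence in the Fourier inversion formula, and gives $\bbP(\mathsf g=g)\sim(2\pi V)^{-1/2}$. Therefore
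\[
T(n,g)=\frac{z_c^{-n}x^{2g}F_n}{3n+2}\,\bbP(\mathsf g=g)\sim\frac{\kappa E}{3\sqrt{2\pi V}}\,(x/e)^{2g-2}z^{-n}.
\]
Since $x\to\infty$ and $v=x\Lambda\ge c\min(x,n)\to\infty$, both factors $\Gamma^*$ tend to $1$. This proves~(\ref{formula}).

\emph{Case 2: $x$ is bounded.} Then $1-w^2=\frac{2x}{3n}(1+O(1/n))$ and $\Lambda=L-\log x+O(1/n)$. As $x\Lambda=v\ge1$, we have $|\log x|=O(\log L)$ and $x\sim v/L$. Using $z=x\sqrt\ga/(6n)$, we find
\[
E\sim\sqrt{\frac x{3n}},\qquad V\sim\frac v4,\qquad z^{-n}\sim\Bigl(\frac{6n}x\Bigr)^ne^x,\qquad x^{-v}=\Bigl(\frac\Lambda v\Bigr)^v\sim\Bigl(\frac Lv\Bigr)^vx^{-x}.
\]
Since $2g-2=n-v$, the right side of~(\ref{formula}) is asymptotic to
\[
\sqrt{\frac2{\pi n}}\Bigl(\frac{6n}e\Bigr)^n\frac{L^v}{v!\,\Gamma(x)} .
\]
By Proposition~\ref{few} and Stirling's formula, so is $T(n,g)$.
\end{proof}

\end{document}
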